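\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Regularity and well-posedness by noise]{Regularity and well-posedness by noise for fully nonlinear degenerate equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a quadratic gradient noise regularizes fully nonlinear second-order equations whatever their structure, and that it restores uniqueness. For noise of Hurst index $H$ and any degenerate elliptic drift of linear growth, solutions are of class $C^\alpha$ in space for all $\alpha<2-2H$. This exponent is optimal for $H\le 1/2$. Degenerate Isaacs equations may have several solutions as soon as their diffusion coefficients are not Lipschitz. They become well posed for H\"older exponents above $1/2$ under Brownian noise, and for any H\"older exponent under sufficiently rough noise. For Lipschitz coefficients and data, Brownian noise of any intensity makes the solution $C^1$.
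\end{abstract}

\maketitle

\section{Introduction}

This paper is about the effect of an irregular signal $\xi$ on the equation
\begin{equation}\label{eq:main}
du+\frac12|Du|^2\circ d\xi_t=F(t,x,Du,D^2u)\,dt\qquad\text{on }[0,T]\times\R^N,
\end{equation}
where $F$ is degenerate elliptic. Gassiat and Gess \cite{GG} discovered that such a signal can make solutions $C^{1,1}$. Their theorem has two hypotheses on the unperturbed equation: it must satisfy the structure condition behind the comparison principle, and it must propagate semiconcavity and semiconvexity. The second hypothesis is very restrictive. For fully nonlinear second-order operators in dimension $N\ge2$ it is verified in \cite{GG} on one side only, and only for concave or convex $F$.

We prove that noise regularizes without either hypothesis, and that it produces a comparison principle where there was none. In the three theorems below,
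\[
\xi=\nu B^H,\qquad \nu\neq0,\quad H\in(0,1),
\]
with $B^H$ a fractional Brownian motion. The exceptional null sets depend neither on $F$ nor on the initial condition. The notion of solution is recalled in Appendix~\ref{app}.

\begin{theorem}\label{thm:reg}
Let $t\in(0,T]$. Almost surely, for every continuous degenerate elliptic $F$ with $|F(r,x,p,X)|\le\Lambda(1+|p|^2+|X|)$ and every solution $u$ of \eqref{eq:main},
\[
u(t,\cdot)\in C^{\alpha}(\R^N)\qquad\text{for all }\alpha<2-2H .
\]
In particular, if $H<1/2$, then $Du(t,\cdot)$ is H\"older continuous of every order below $1-2H$.
\end{theorem}

No convexity, ellipticity constant or modulus of continuity of $F$ enters. In contrast, without noise even uniform ellipticity yields no universal H\"older exponent for the gradient \cite{NV}. For $H\le1/2$ and $N\ge2$ the exponent $2-2H$ cannot be improved (Section~\ref{sec:opt}). Operators of polynomial growth are covered by Proposition~\ref{prop:fbm}.

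Our principal result concerns the Isaacs operators of stochastic differential games,
\begin{equation}\label{eq:isaacs}
F(t,x,p,X)=\inf_{\mathsf a}\sup_{\mathsf b}\Big\{\tr\big(\sigma_{\mathsf{ab}}\sigma_{\mathsf{ab}}^{T}(t,x,p)X\big)+f_{\mathsf{ab}}(t,x,p)\Big\},
\end{equation}
with possibly degenerate coefficients that are Lipschitz in $p$ and only $\gamma$-H\"older in $x$.

\begin{theorem}\label{thm:wp}
Almost surely, the following holds for every $F$ satisfying Assumption~\ref{as:isaacs} with
\[
\gamma>\max\Big(H,\frac{2H}{1+2H}\Big)
\]
and every $u_0\in BUC(\R^N)$. Equation \eqref{eq:main} has exactly one solution $u$ with $u(0)=u_0$. It lies above every subsolution starting below $u_0$ and below every supersolution starting above $u_0$. It is the uniform limit of the solutions obtained by mollifying the coefficients.
\end{theorem}

For $\xi\equiv0$ uniqueness fails for \emph{every} $\gamma<1$, already for linear equations in the plane (Example~\ref{ex:nonunique}). Thus Brownian noise lowers the required regularity from Lipschitz to $C^{\gamma}$ with $\gamma>1/2$, and any $\gamma>0$ is reached by taking $H$ small. To our knowledge, this is the first result of well-posedness by noise for fully nonlinear second-order equations.

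Brownian noise has the same scaling as the second-order term, and Theorem~\ref{thm:reg} then stops just short of differentiability. For Lipschitz coefficients we reach it.

\begin{theorem}\label{thm:C1}
Let $H=1/2$ and $t\in(0,T]$. Almost surely, for every $F$ satisfying Assumption~\ref{as:isaacs} with $\gamma=1$ and every bounded Lipschitz $u_0$, the function $u(t,\cdot)$ is $C^1$, with bounded and uniformly continuous gradient.
\end{theorem}

There is no condition on the intensity $\nu$. Some loss with respect to $C^{1,1}$ is unavoidable, since that regularity fails for the $p$-Laplace equation below a critical intensity \cite[Section~6]{GG}.

The proofs rest on two observations. First, one need not propagate bounds on $D^2u$. It suffices to show that $u(t)$ is \emph{close} to a $C^{1,1}$ function at every scale, and this requires only paraboloid barriers. Second, the resulting regularity can be fed into a doubling of variables that is restarted on short time intervals and follows a characteristic of the noise. In this moving frame the doubling sees the oscillation of $Du$ rather than its size.

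We do not know whether the threshold in Theorem~\ref{thm:wp} is sharp, and Theorem~\ref{thm:C1} comes with no explicit modulus. As in \cite{GG}, only the quadratic Hamiltonian is treated.

\subsection{Literature}
Pathwise viscosity solutions are due to Lions and Souganidis \cite{LS98,S19}. Under the usual structure condition on $F$, equation \eqref{eq:main} is well posed by \cite{FGLS}. The closest work to ours is \cite{GG}, whose case $F=0$ is the model for Theorem~\ref{thm:approx}. Lions and Souganidis \cite{LS20} treated uniformly convex Hamiltonians without drift. Decay estimates with one-dimensional quasilinear drifts were obtained in \cite{GGLS24}, and fractional Sobolev estimates for conservation laws with rough flux in \cite{CGe}. The results on well-posedness by noise in \cite{FGP,CGu,GM} use additive or linear transport noise, which averages the coefficients in space. No such averaging is used here, and the noise in \eqref{eq:main} is scalar and vanishes at critical points of $u$.

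On the deterministic side, a superquadratic Hamiltonian is known to give H\"older estimates regardless of the second-order term \cite{CS}. For uniformly elliptic equations, regularity of solutions was used to obtain uniqueness with H\"older coefficients by Ishii and Lions \cite{IL} (exponents above $1/2$) and by Krylov \cite{K} (slightly below $1/2$).

We borrow several ideas. The double convolution is that of Lasry and Lions \cite{LL}. Comparison with convolutions at the extrema of the path appears, for $F=0$, in \cite{GGLS20}. The removal of the path by a time-dependent convolution goes back to \cite{LS98,FGLS}. Summing errors of order $o(\tau)$ over intervals of length $\tau$ is in the spirit of Davie \cite{D}. Comparing $u$ with a multiple of itself to bound the gradient is a classical device \cite{L85}.

\subsection{Organization of the paper}
Section~\ref{sec:abstract} states three deterministic results, valid path by path. In Section~\ref{sec:appl} we deduce Theorems~\ref{thm:reg}--\ref{thm:C1} from them and give examples. The deterministic results are proved in Sections~\ref{sec:approx} and~\ref{sec:doubling}. Section~\ref{sec:opt} is devoted to optimality, and Appendix~\ref{app} to the notion of solution.

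\subsection{Notation}
For $\alpha\in(1,2)$ we write $C^\alpha=C^{1,\alpha-1}$. H\"older norms include the supremum norm. For $\ell>0$ let
\[
S_\ell g(x)=\sup_y\Big\{g(y)-\frac{|x-y|^2}{2\ell}\Big\},\qquad S_{-\ell}g=-S_\ell(-g),\qquad S_0g=g .
\]
These operators are monotone and commute with the addition of constants. For $\ell,\ell'\ge0$ they satisfy $S_\ell S_{\ell'}=S_{\ell+\ell'}$ and $S_\ell S_{-\ell}g\le g\le S_{-\ell}S_\ell g$. Bounds on $D^2w$ are meant in the sense of distributions, and a bound involving $1/0$ is void. Constants $C$ may change from line to line.

\section{Main abstract results}\label{sec:abstract}

In this section $\xi$ is any continuous path.

\begin{assumption}\label{as:growth}
$F$ is continuous and nondecreasing in $X$, and for some $\Lambda>0$, $q\ge1$,
\[
|F(t,x,p,X)|\le\Lambda(1+|p|^2+|X|)^q .
\]
\end{assumption}

Given $0\le s<t\le T$, let $\underline\xi$ and $\overline\xi$ be the minimum and maximum of $\xi$ on $[s,t]$, and put
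\begin{gather*}
L^+(s,t)=\xi_t-\underline\xi,\qquad L^-(s,t)=\overline\xi-\xi_t,\\
\cE(s,t)=\int_s^t\Big(1+\frac1{\xi_r-\underline\xi}+\frac1{\overline\xi-\xi_r}\Big)^q\,dr .
\end{gather*}

\begin{theorem}\label{thm:approx}
Let Assumption~\ref{as:growth} hold, let $u$ be a solution and let $s<t$. There is a function $w$ with
\[
-\frac{I}{L^-(s,t)}\le D^2w\le\frac I{L^+(s,t)},\qquad \|u(t)-w\|_\infty\le C\,\cE(s,t),
\]
where $C$ depends only on $N,\Lambda,q$ and $\|u\|_\infty$. If $u$ is $K$-Lipschitz in $x$, then so is $w$, and $\cE(s,t)$ may be replaced by $(t-s)(1+1/\eta)^q+\eta K^2$ for any $\eta>0$.
\end{theorem}

\begin{assumption}\label{as:isaacs}
$F$ has the form \eqref{eq:isaacs}. There are $\Lambda>0$ and $\gamma\in(0,1]$ such that every pair $(\sigma,f)=(\sigma_{\mathsf{ab}},f_{\mathsf{ab}})$ satisfies $|\sigma|\le\Lambda$, $|f(t,x,0)|\le\Lambda$ and
\begin{align*}
|\sigma(t,x,p)-\sigma(t,y,p')|&\le\Lambda\big(|x-y|^\gamma+|p-p'|\big),\\
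|f(t,x,p)-f(t,y,p')|&\le\Lambda\big(|x-y|^\gamma(1+|p|)+|p-p'|\big).
\end{align*}
The coefficients are continuous in $t$, uniformly in $\mathsf a,\mathsf b,x$ and bounded $p$.
\end{assumption}

After enlarging $\Lambda$, this implies Assumption~\ref{as:growth} with $q=1$, and Assumption~\ref{as:isaacs} for every smaller $\gamma$. Two such operators are called \emph{$\kappa$-close} if they have the same index sets and their coefficients satisfy $|\sigma-\tilde\sigma|\le\kappa$ and $|f-\tilde f|\le\kappa(1+|p|)$.

\begin{theorem}\label{thm:comp}
Let $\gamma\in(0,1)$, let $A:(0,T]\to[1,\infty]$ be measurable, and assume one of the following.
\begin{enumerate}
\item[(i)] $2-2\gamma<\alpha<1$ and $A\in L^1_{loc}((0,T])$.
\item[(ii)] $\alpha=1+\beta\in(1,2)$, $A\in L^{1/(1-\beta)}_{loc}((0,T])$, and $\xi$ is H\"older continuous of some order larger than $h\in(0,1/2)$, where
\[
\frac1{2-2\gamma}+\min\Big(\frac12-h,\ \frac{h\beta}{1-\beta}\Big)>1 .
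\]
\end{enumerate}
Let $F_n,\tilde F_n$ satisfy Assumption~\ref{as:isaacs} with fixed $\Lambda,\gamma$ and be $\kappa_n$-close, with $\kappa_n\to0$. Let $u_n$ be a subsolution for $F_n$ and $v_n$ a supersolution for $\tilde F_n$, bounded uniformly in $n$, with $u_n(0)\le u_0\le v_n(0)$ for some $u_0\in BUC(\R^N)$. Suppose that for each $n$ one of the two functions has $C^\alpha$ norm at most $A(t)$ at every time $t>0$. Then
\[
\limsup_{n\to\infty}\ \sup_{[0,T]\times\R^N}(u_n-v_n)\le0 .
\]
\end{theorem}

Let $z$ be the piecewise affine function taking the values $0,\,4,\,2,\,2+\frac1{100}$ at $0,\frac13,\frac23,1$. We say that $\xi$ \emph{zigzags at $t$} if, for every $\eta\in(0,1)$, there are arbitrarily small $\delta>0$ such that
\begin{equation}\label{eq:zigzag}
\big|\xi_{s+r(t-s)}-\xi_s-\delta z(r)\big|\le\eta\delta\quad\text{for all }r\in[0,1],\qquad\text{where }s=t-\eta\delta^2 .
\end{equation}

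\begin{theorem}\label{thm:zigzag}
Let Assumption~\ref{as:isaacs} hold with $\gamma=1$, and let $u$ be a solution with $u(0)$ Lipschitz. Then $u$ is Lipschitz in $x$, uniformly on $[0,T]$. If $\xi$ zigzags at $t$, then $Du(t,\cdot)$ is uniformly continuous.
\end{theorem}

\section{Applications}\label{sec:appl}

We now take $\xi=\nu B^H$. We use Molchan's theorem \cite{M}: as $\eps\to0$,
\begin{equation}\label{eq:molchan}
\P\Big(\max_{[0,1]}B^H\le\eps\Big)=\eps^{\frac{1-H}H+o(1)},\qquad
\P\Big(\max_{[-1,1]}B^H\le\eps\Big)=\eps^{\frac1H+o(1)} .
\end{equation}

\begin{proposition}\label{prop:fbm}
Let $q\ge1$ with $qH<1$, and set
\[
\alpha_*=\frac{2(1-qH)}{1-qH+H},\qquad m=\max\Big(1,\frac1{2qH}\Big).
\]
For each $\alpha\in(0,\alpha_*)\setminus\{1\}$ there is a measurable function $A(t)\ge1$ of $t$ and of the path, with $\E A(t)^m$ locally bounded on $(0,T]$, such that under Assumption~\ref{as:growth} every solution satisfies
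\[
\|u(t)\|_{C^\alpha}\le CA(t)\qquad\text{for all }t\in(0,T].
\]
Here $C$ depends only on $N,\Lambda,q,\alpha$ and $\|u\|_\infty$.
\end{proposition}

\begin{proof}
Let $\tau_j=2^{-2j/(1-qH+H)}$, so that $\tau_j^{1-qH}=2^{-2j}\tau_j^{-H}=2^{-j\alpha_*}$. Let $j(t)$ be the least $j\ge0$ with $\tau_j\le t$. For the interval $[t-\tau_j,t]$, put $L_j=\max(L^+,L^-)$ if $\alpha<1$ and $L_j=\min(L^+,L^-)$ if $\alpha>1$. Define
\[
Z_j=\tau_j^{qH-1}\cE(t-\tau_j,t)+\frac{\tau_j^H}{L_j},\qquad
A(t)=2^{\alpha j(t)}+\sum_{j\ge j(t)}2^{j(\alpha-\alpha_*)}Z_j .
\]

\emph{Moments.} For $r\in(0,1)$, the variable $\max_{[0,1]}B^H-B^H_r$ dominates a copy of $\min(r,1-r)^H\max_{[-1,1]}B^H$. Since $mq<1/H$ and $qH<1$, \eqref{eq:molchan}, scaling and Minkowski's inequality bound the first term of $Z_j$ in $L^m$, uniformly in $j$ and $t$. If $\alpha<1$, then $2L_j\ge\overline\xi-\xi_{t-\tau_j/2}$, and the same argument bounds the second term. If $\alpha>1$, then $H<1/(q+1)\le1/2$, so $m<(1-H)/H$, and we use the first part of \eqref{eq:molchan}. Thus $\E A(t)^m$ is locally bounded.

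\emph{Regularity.} Write $\Delta_y g=g(\cdot+y)+g(\cdot-y)-2g$, and let $j\ge j(t)$. If $\alpha>1$, Theorem~\ref{thm:approx} gives
\begin{equation}\label{eq:second}
|\Delta_yu(t)|\le C2^{-j\alpha_*}Z_j\qquad\text{for }|y|\le2^{-j}.
\end{equation}
Hence $|\Delta_yu(t)|\le CA(t)|y|^\alpha$ for all $y$, which is the second-difference characterization of $C^\alpha$.

If $\alpha<1$, we get one of the two inequalities in \eqref{eq:second}, with the same sign for all points and all $|y|\le2^{-j}$. Let $\omega$ be the modulus of continuity of $u(t)$. Apply the identity $2(g(x+y)-g(x))=g(x+y)-g(x-y)+\Delta_yg(x)$ to $g=\pm u(t)$, according to that sign. This gives
\[
2\,\omega(2^{-j-1})\le\omega(2^{-j})+C2^{-j\alpha_*}Z_j .
\]
By iteration, $2^{j\alpha}\omega(2^{-j})\le CA(t)$.
\end{proof}

Theorem~\ref{thm:reg} is the case $q=1$, where $\alpha_*=2-2H$.

\begin{proof}[Proof of Theorem~\ref{thm:wp}]
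We may assume $\gamma<1$. If $H\ge1/2$, choose $\alpha\in(2-2\gamma,2-2H)$. If $H<1/2$, the hypothesis on $\gamma$ reads $\frac1{2-2\gamma}>\frac12+H$. The inequality in Theorem~\ref{thm:comp}(ii) then holds for $h<H$ and $\beta<1-2H$ close enough to these values, and $1/(1-\beta)<1/(2H)=m$. In both cases Proposition~\ref{prop:fbm} and Fubini's theorem show that (i) or (ii) holds almost surely. Rational parameters suffice, so one null set serves for all $\gamma$.

Mollify the coefficients in $x$ at scale $1/n$. The resulting operators $F^n$ satisfy Assumption~\ref{as:isaacs} with the same constants, are $\Lambda n^{-\gamma}$-close to $F$, and have Lipschitz coefficients. By Appendix~\ref{app} there are solutions $u^n$ for $F^n$ with $u^n(0)=u_0$ and $\|u^n\|_\infty\le\|u_0\|_\infty+\Lambda T$. They satisfy the bound of Proposition~\ref{prop:fbm} uniformly in $n$. Theorem~\ref{thm:comp}, applied to any two subsequences, shows that $(u^n)$ is uniformly Cauchy. Its limit $u$ is a solution by stability.

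Finally, $u$ itself satisfies the bound of Proposition~\ref{prop:fbm}. Theorem~\ref{thm:comp} with constant sequences therefore compares it with any subsolution or supersolution, and uniqueness follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C1}]
Fix $\eta$. By scaling and the support theorem, the event \eqref{eq:zigzag} has a positive probability independent of $\delta$. Hence, with positive probability, it occurs for infinitely many $\delta=1/n$. This is a germ event for the Brownian motion $r\mapsto\xi_t-\xi_{t-r}$, so it has probability one by Blumenthal's law. The proof of Theorem~\ref{thm:zigzag} uses only a sequence $\eta\to0$, so that theorem applies almost surely.
\end{proof}

\begin{example}[Non-uniqueness without noise]\label{ex:nonunique}
This is a planar version of Girsanov's example \cite{Gi}. Let $N=2$, $\gamma\in(0,1)$ and $\max(0,2\gamma-1)<c<1$. With $\hat x=x/|x|$, put
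\[
\sigma(x)=\min(|x|,1)^\gamma\big(\hat x\otimes\hat x+\sqrt c\,(I-\hat x\otimes\hat x)\big),\qquad F=\tr(\sigma\sigma^TX).
\]
Then $\sigma$ is $\gamma$-H\"older, and $F$ acts on radial functions as $\min(r,1)^{2\gamma}(\partial_r^2+\frac cr\partial_r)$. The scale density $r^{-c}$ and the speed density $r^{c-2\gamma}$ are both integrable at $0$, which is therefore a regular boundary point \cite[Section~15.6]{KT}.

Let $\rho$ be the associated diffusion, either absorbed or instantaneously reflected at $0$. Both processes are Feller and satisfy Dynkin's formula for smooth even functions, the generator vanishing at $0$. Hence in both cases $u(t,x)=\E_{|x|}\min(\rho_t,1)$ is a viscosity solution of $\partial_tu=F$. (At the origin, average the test function over rotations.) The two solutions have the same Lipschitz initial condition and differ at $x=0$.
\end{example}

\begin{example}
Theorem~\ref{thm:C1} applies in every dimension to the eigenvalues $F=\lambda_k(D^2u)$ and to the mean curvature operator for graphs. It also applies to $F=D^2u\,Du\cdot Du$ and to $F=\operatorname{div}(|Du|^{n-1}Du)$ with $n\ge3$. In the last two cases $\sigma$ is independent of $x$ and locally Lipschitz in $p$. The Lipschitz constant of $u$ then does not increase, so $\sigma$ may be truncated.
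\end{example}

\section{Proof of Theorem \ref{thm:approx}}\label{sec:approx}

\begin{lemma}\label{lem:barrier}
Let Assumption~\ref{as:growth} hold. If $u$ is a subsolution and $\ell(r)=\mathrm{const}+\xi_r$ is positive on $[s,t]$, then
\[
S_{\ell(t)}u(t)\le S_{\ell(s)}u(s)+C\int_s^t\Big(1+\frac1{\ell(r)}\Big)^qdr .
\]
If $u$ is a supersolution and $\ell(r)=\mathrm{const}-\xi_r$ is positive on $[s,t]$, then
\[
S_{-\ell(t)}u(t)\ge S_{-\ell(s)}u(s)-C\int_s^t\Big(1+\frac1{\ell(r)}\Big)^qdr .
\]
The constant depends only on $N,\Lambda,q$ and $\|u\|_\infty$.
\end{lemma}

\begin{proof}
By symmetry we consider subsolutions. Fix $y$, and let $G(r)=S_{\ell(r)}u(r)(y)$, a continuous function. Suppose that $G-g$ has an interior local maximum at $r_0$, with $g\in C^1$. Let $x_0$ attain the supremum defining $G(r_0)$. Then
\[
u(r,x)-\frac{|x-y|^2}{2\ell(r)}-g(r)
\]
has a local maximum at $(r_0,x_0)$. The paraboloid is a test function in the sense of Definition~\ref{def:sol}, and its gradient $p$ at this point satisfies $|p|^2\le4\|u\|_\infty/\ell(r_0)$. So $g'(r_0)\le C(1+1/\ell(r_0))^q$. Thus $G'\le C(1+1/\ell)^q$ in the viscosity sense, and we integrate.
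\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
We may assume that $\xi$ is not constant on $[s,t]$. Apply Lemma~\ref{lem:barrier} with $\ell=\xi-\underline\xi+\eta$ and with $\ell=\overline\xi-\xi+\eta$, and let $\eta\downarrow0$. With $E=C\cE(s,t)$ we obtain, for $s\le r\le r'\le t$,
\begin{align}
S_{\xi_{r'}-\underline\xi}\,u(r')&\le S_{\xi_r-\underline\xi}\,u(r)+E,\label{eq:up}\\
S_{\xi_{r'}-\overline\xi}\,u(r')&\ge S_{\xi_r-\overline\xi}\,u(r)-E.\label{eq:down}
\end{align}
In the Lipschitz case we keep $\eta$ fixed and use $0\le S_{\ell+\eta}g-S_\ell g\le\eta K^2/2$. This gives \eqref{eq:up} and \eqref{eq:down} with $E=C(t-s)(1+1/\eta)^q+\eta K^2/2$.

Let the minimum of $\xi$ be attained at $t_1$ and the maximum at $t_2$. By symmetry assume $t_1<t_2$. Write $a=L^+(s,t)$, $b=L^-(s,t)$, and set
\[
g=S_{-(a+b)}u(t_1),\qquad w=S_bg .
\]
By the Lasry--Lions theorem (\cite{LL}, \cite[Proposition~4.2]{GG}), $-I/b\le D^2w\le I/a$. The Lipschitz constant of $w$ is at most that of $u(t_1)$.

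From \eqref{eq:down} between $t_1$ and $t$ we get $S_{-b}u(t)\ge g-E$, hence
\[
u(t)\ge S_bS_{-b}u(t)\ge w-E .
\]
From \eqref{eq:up} between $t_1$ and $t_2$ we get $S_{a+b}u(t_2)\le u(t_1)+E$, hence $u(t_2)\le g+E$. Using \eqref{eq:up} again, now between $t_2$ and $t$,
\[
S_au(t)\le S_{a+b}u(t_2)+E\le S_aw+2E .
\]
Therefore $u(t)\le S_{-a}S_aw+2E$. If $a>0$, then $w$ is touched from above at each point by a paraboloid with Hessian $I/a$, so $S_{-a}S_aw=w$. This identity is trivial if $a=0$. We conclude that $u(t)\le w+2E$.
\end{proof}

\section{Doubling of variables along the noise}\label{sec:doubling}

\subsection{The basic estimate}
We work on an interval $[0,\tau]$ with $\xi_0=0$. Given $x_0,p_0\in\R^N$, define
\begin{equation}\label{eq:galilei}
\hat u(t,x)=u(t,x_0+p_0\xi_t+x)-p_0\cdot x-\tfrac12|p_0|^2\xi_t .
\end{equation}
This change of variables preserves the class of test functions. It transforms \eqref{eq:main} into the same equation with $F(t,x_0+p_0\xi_t+x,\,p_0+p,\,X)$ in place of $F$.

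\begin{lemma}\label{lem:doubling}
Let $F,\tilde F$ satisfy Assumption~\ref{as:isaacs} and be $\kappa$-close. Let $u$ be a subsolution for $F$ and $v$ a supersolution for $\tilde F$. Let $\mu\in[0,1]$, $\lambda=1/(1+\mu)$ and $\eps,R\in C^1([0,\tau])$. Set $e=\eps+\mu\xi$ and assume that on $[0,\tau]$
\begin{equation}\label{eq:admissible}
e>0,\qquad R>0,\qquad |\xi|\le R/4,\qquad \xi^2\le eR/16 .
\end{equation}
For $p,k\in\R^N$ write $Q=e|p|^2+R|k|^2$. There is $C_0=C_0(N,\Lambda)$ with the following property. If a constant $\Gamma$ satisfies, for all $t,p,k$,
\begin{multline}\label{eq:condition}
C_0\Big[\frac{(eQ)^\gamma+\kappa^2+\mu^2(1+|p|^2)+|k|^2}{e}+Q+e(1+|p_0|^2)+\frac1R\Big]\\
+\frac12\big(\dot\eps|p|^2+\dot R|k|^2\big)\le\Gamma,
\end{multline}
then for all $t,x,y$,
\[
\lambda\hat u(t,x)-\hat v(t,y)\le\frac{|x-y|^2}{e(t)}+\frac{|y|^2}{R(t)}+G_0+\Gamma t,
\]
where
\[
G_0=\sup_{x,y}\Big\{\lambda\hat u(0,x)-\hat v(0,y)-\frac{|x-y|^2}{2\eps(0)}-\frac{|y|^2}{2R(0)}\Big\}.
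\]
\end{lemma}

\begin{proof}
\emph{Step 1: the penalization.} Write $\mathbf x=(x,y)$, and write the dual variable as $P=(p,k-p)$, so that $P\cdot\mathbf x=p\cdot(x-y)+k\cdot y$. Define symmetric matrices on $\R^{2N}$ by
\[
P\cdot \mathsf N_tP=\eps|p|^2+R|k|^2,\qquad J=\diag(I/\lambda,-I),\qquad M_t=\mathsf N_t+\xi_tJ .
\]
Then $P\cdot M_tP=Q+2\xi\,p\cdot k-\xi|k|^2$, which is at least $Q/2$ by \eqref{eq:admissible}. Consequently
\begin{equation}\label{eq:Minv}
\tfrac12\,\mathbf x\cdot M_t^{-1}\mathbf x\le\frac{|x-y|^2}e+\frac{|y|^2}R .
\end{equation}
Since $\hat u$ and $\hat v$ grow at most linearly, the function
\[
G(t)=\sup_{\mathbf x}\big\{\lambda\hat u(t,x)-\hat v(t,y)-\tfrac12\,\mathbf x\cdot M_t^{-1}\mathbf x\big\}
\]
is finite and continuous, and $G(0)=G_0$. It suffices to prove that $G'\le\Gamma$ in the viscosity sense. So let $G-g$ have a local maximum at $t_0\in(0,\tau)$, with $g\in C^1$.

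\emph{Step 2: removing the path.} For small $\ell_0>0$ and $t$ near $t_0$, put
\[
\ell^\pm(t)=\ell_0\pm(\xi_t-\xi_{t_0}),\qquad U(t)=S_{\ell^+(t)}\hat u(t),\qquad V(t)=S_{-\ell^-(t)}\hat v(t).
\]
The inf-convolution of two positive quadratic forms adds their inverse matrices. Therefore
\[
G(t)=\sup_{\mathbf x}\big\{\lambda U(t,x)-V(t,y)-\tfrac12\,\mathbf x\cdot\widehat M_t^{-1}\mathbf x\big\},
\]
where
\[
\widehat M_t=M_t-\diag(\ell^+I/\lambda,\ell^-I)=\mathsf N_t+\xi_{t_0}J-\ell_0\diag(I/\lambda,I).
\]
This matrix is $C^1$ in $t$, and we choose $\ell_0$ so small that $\widehat M_{t_0}\ge M_{t_0}/2$.

By Lemma~\ref{lem:conv}, $U$ and $V$ are a subsolution and a supersolution in the ordinary viscosity sense. Let $\mathbf x_*$ attain the last supremum at time $t_0$, and let $P=\widehat M_{t_0}^{-1}\mathbf x_*=(p,k-p)$. The parabolic theorem of sums \cite[Theorem~8.3]{CIL} gives $X,Y$ with $\diag(X,-Y)\le2\widehat M_{t_0}^{-1}\le4M_{t_0}^{-1}$ and
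\begin{equation}\label{eq:sums}
g'(t_0)-\tfrac12P\cdot\dot{\mathsf N}_{t_0}P\le\lambda F\big(t_0,x,p/\lambda,X/\lambda\big)-\tilde F\big(t_0,y,p-k,Y\big).
\end{equation}
Here $F,\tilde F$ denote the operators transformed by \eqref{eq:galilei}. Because of the shift in Lemma~\ref{lem:conv}, they are evaluated at
\[
(x,y)=\mathbf x_*+\ell_0\diag(I/\lambda,I)P=M_{t_0}P .
\]
In particular $x-y=ep+\xi k$, so that $|x-y|^2\le2eQ$.

\emph{Step 3: the error.} The two gradients in \eqref{eq:sums} differ by $\mu p+k$. Fix $\mathsf a,\mathsf b$, and let $(\sigma_1,f_1)$ and $(\sigma_2,f_2)$ be the values of the coefficients in the two terms. With $\rho=|x-y|^\gamma+\kappa$, Assumption~\ref{as:isaacs} yields
\begin{align*}
|\sigma_1-\sigma_2|&\le C(\rho+\mu|p|+|k|),\\
|\lambda f_1-f_2|&\le C(\rho+\mu)(1+|p_0|+|p|)+C|k|\\
&\le C\Big[\frac{\rho^2+\mu^2}e+e(1+|p_0|^2)+Q+\frac1R\Big].
\end{align*}
Applying \eqref{eq:Minv} to the columns of $\sigma_1,\sigma_2$, we also have
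\[
\tr(\sigma_1\sigma_1^TX)-\tr(\sigma_2\sigma_2^TY)\le8\Big(\frac{|\sigma_1-\sigma_2|^2}e+\frac{|\sigma_2|^2}R\Big).
\]
Thus the right side of \eqref{eq:sums} is at most the first term in \eqref{eq:condition}, for a suitable $C_0$. Hence $g'(t_0)\le\Gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:comp}}
We omit the index $n$ and write $\mathfrak m(t)=\sup_x(u-v)(t,x)$. Fix a small $\tau>0$ and set
\[
\varsigma=\tau^{1/(2-2\gamma)} .
\]
Since $\kappa_n\to0$, we may assume $\kappa^2\le\varsigma^2/\tau$. In Steps 1--3 we consider one time interval of length at most $\tau$, translated so that it starts at $0$ and $\xi_0=0$. We denote by $A$ the bound on the $C^\alpha$ norm at its initial time, and by $\|\xi\|$ the supremum of $|\xi|$ on it.

\emph{Step 1: choice of the penalization.} In Lemma~\ref{lem:doubling} take $\mu=0$ and
\[
\eps(t)=\eps_0(2-t/\tau),\qquad R(t)=R_0(2-t/\tau).
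\]
Suppose that
\begin{equation}\label{eq:window}
\|\xi\|\le\frac{R_0}4,\qquad\|\xi\|^2\le\frac{\eps_0R_0}{16},\qquad C_0\,\tau\Big(1+\frac1{\eps_0R_0}\Big)\le\frac18 .
\end{equation}
Then \eqref{eq:admissible} holds, and the last term in \eqref{eq:condition} is at most $-Q/(4\tau)$. By \eqref{eq:window} and Young's inequality,
\[
C_0\Big(Q+\frac{|k|^2}e\Big)\le\frac Q{8\tau},\qquad
C_0\frac{(eQ)^\gamma}e\le\frac Q{8\tau}+\frac{C\varsigma^2}{\tau\eps_0}.
\]
Lemma~\ref{lem:doubling}, evaluated at $x=y=0$, therefore gives
\begin{equation}\label{eq:onestep}
(u-v)(t,x_0+p_0\xi_t)\le G_0+C\Big(\frac{\varsigma^2}{\eps_0}+\tau\eps_0(1+|p_0|^2)+\frac\tau{R_0}\Big).
\end{equation}

\emph{Step 2: case (i).} Take $p_0=0$ and $\eps_0=\varsigma^{2-\alpha}/A$. Whichever of the two functions is regular, we have $u(0,x)-v(0,y)\le\mathfrak m(0)+A|x-y|^\alpha$. Hence $G_0\le\mathfrak m(0)+CA\varsigma^\alpha$. Letting $R_0\to\infty$ in \eqref{eq:onestep}, with $x_0$ arbitrary, we obtain
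\begin{equation}\label{eq:casei}
\mathfrak m(t)\le\mathfrak m(0)+CA\,\tau^{\alpha/(2-2\gamma)} .
\end{equation}

\emph{Step 3: case (ii).} Let $\delta=\tau^h$. For small $\tau$ we have $\|\xi\|\le\delta/16$, wherever the interval lies in $[0,T]$. Mollify the regular function at time $0$ at the scale $r$ defined by $CAr^{\beta-1}=1/\delta$. This gives a function $w$ with $\|D^2w\|_\infty\le1/\delta$ and $\|Dw\|_\infty^2\le C/\delta$. The difference between the regular function and $w$ has Lipschitz constant at most
\[
\theta=C(A\delta^\beta)^{1/(1-\beta)} .
\]
For arbitrary $x_0$, take $p_0=Dw(x_0)$. Then
\[
\hat u(0,x)-\hat v(0,y)\le\mathfrak m(0)+|x-y|\Big(\theta+\frac{|y|+|x-y|}\delta\Big).
\]
Choose
\[
\eps_0=\frac{\varsigma}{\theta+\sqrt\tau/\delta},\qquad R_0=\frac{\delta^2}{16\eps_0}.
\]
For small $\tau$ we have $\eps_0\le\delta\varsigma/\sqrt\tau\le\delta/8$. Then \eqref{eq:window} holds, because $h<1/2$, and Young's inequality gives $G_0\le\mathfrak m(0)+4\eps_0\theta^2$. The map $x_0\mapsto x_0+\xi_tDw(x_0)$ is onto, since $|\xi_t|\,\|D^2w\|_\infty<1$. So \eqref{eq:onestep} yields
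\begin{align}
\mathfrak m(t)&\le\mathfrak m(0)+C\varsigma\Big(\theta+\frac{\sqrt\tau}\delta\Big)\notag\\
&\le\mathfrak m(0)+C\tau^{\frac1{2-2\gamma}}\Big(\tau^{\frac12-h}+A^{\frac1{1-\beta}}\tau^{\frac{h\beta}{1-\beta}}\Big).\label{eq:caseii}
\end{align}

\emph{Step 4: summation.} We return to the original time. By hypothesis, the increments in \eqref{eq:casei} and \eqref{eq:caseii} are at most $CA^j\tau^{1+c}$ for some $c>0$, with $j=1$ and $j=1/(1-\beta)$ respectively. Fix $t_0>0$, and let $\tau<t_0$. Averaging over $t_1\in[t_0,t_0+\tau)$, we find a grid $t_i=t_1+(i-1)\tau$ with
\[
\tau\sum_{t_i\le T}A(t_i)^j\le\int_{t_0}^TA^j\,dt .
\]
Summing over the grid,
\[
\sup_{[0,T]}\mathfrak m\le\sup_{[0,2t_0]}\mathfrak m+C\tau^c\int_{t_0}^TA^j\,dt .
\]
By Lemma~\ref{lem:barrier}, $\mathfrak m(t)\le\|S_\ell u_0-S_{-\ell}u_0\|_\infty+Ct(1+1/\ell)$ as long as $|\xi-\xi_0|\le\ell/2$ on $[0,t]$. Since $u_0\in BUC$, it follows that $\limsup_{t_0\to0}\sup_{[0,2t_0]}\mathfrak m\le0$, uniformly in $n$. We conclude by letting $n\to\infty$, then $\tau\to0$, then $t_0\to0$. \qed

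\subsection{Proof of Theorem \ref{thm:zigzag}}
We use Lemma~\ref{lem:doubling} with $v=u$, $\kappa=0$ and $\gamma=1$.

\emph{Step 1: Lipschitz bound.} Take $\mu=0$, $p_0=0$ and $(\eps,R)=(\eps_0,R_0)\exp(-6C_0t)$ on $[0,T]$. For $R_0$ large, \eqref{eq:admissible} holds and $eR\ge1$, so \eqref{eq:condition} holds with $\Gamma=C(\eps_0+1/R_0)$. Also $G_0\le C\eps_0$. Letting $R_0\to\infty$ gives
\[
u(t,x)-u(t,y)\le C\big(|x-y|^2/\eps_0+\eps_0\big)\qquad\text{for all }\eps_0>0 .
\]
Thus $u$ is $K$-Lipschitz in $x$ for some $K$. Constants below may depend on $K$ and $\|u\|_\infty$, but not on $\eta,\delta,\mu$ or $x_0$.

\emph{Step 2: flatness.} Let $\eta$ be small, let $\delta\le1$ satisfy \eqref{eq:zigzag}, and put $\vartheta=\eta^{1/4}$ and $\tau=\eta\delta^2/3$. On the interval $[s,t-\tau]$ we have $L^\pm\ge\delta$. Use the Lipschitz version of Theorem~\ref{thm:approx}, with parameter $\sqrt\eta\,\delta$. It gives a $K$-Lipschitz function $w$ with
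\[
\|D^2w\|_\infty\le1/\delta,\qquad\|u(t-\tau)-w\|_\infty\le C\sqrt\eta\,\delta\le C\vartheta\delta .
\]
Translate $[t-\tau,t]$ to $[0,\tau]$, with $\xi_0=0$. By \eqref{eq:zigzag},
\[
-2\eta\delta\le\xi\le\delta/64\quad\text{on }[0,\tau],\qquad\xi_\tau\ge\delta/200 .
\]
Fix $x_0$, let $p_0=Dw(x_0)$, and subtract the constant $w(x_0)$ from $u$. Then $\hat u$ is $2K$-Lipschitz in $x$, and
\begin{equation}\label{eq:flat}
|\hat u(0,x)|\le C\vartheta\delta+\frac{|x|^2}{2\delta},\qquad\hat u(\tau,x)\le C\vartheta\delta+\frac{|x|^2}{2\delta}.
\end{equation}
The second inequality follows from the first by Lemma~\ref{lem:barrier}, applied to $u$ with $\ell=\delta+\xi$ at the point $x_0-\delta p_0$.

\emph{Step 3: from flatness to the gradient.} For $\mu\in(0,1]$ take
\[
\eps(r)=\mu\vartheta\delta\Big(3-\frac r\tau\Big),\qquad R(r)=\frac\delta\mu\Big(1-\frac r{2\tau}\Big).
\]
For small $\eta$ we have $\mu\vartheta\delta\le e\le\mu\delta$ and $eR\ge\frac\delta2(2\vartheta\delta+\xi)$, and \eqref{eq:admissible} follows. The bracket in \eqref{eq:condition} is at most
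\[
\frac C{\vartheta\delta}\Big(\mu+\mu|p|^2+\frac{|k|^2}\mu\Big),
\]
while the last term is at most $-\frac1{\vartheta^3\delta}\big(\mu|p|^2+|k|^2/\mu\big)$. So for small $\eta$, \eqref{eq:condition} holds with $\Gamma=C\mu/(\vartheta\delta)$, and $\Gamma\tau\le C\mu\vartheta\delta$.

Since $0\le1-\lambda\le\mu$, \eqref{eq:flat} gives
\[
\lambda\hat u(0,x)-\hat u(0,y)\le2K|x-y|+\mu\Big(C\vartheta\delta+\frac{|y|^2}{2\delta}\Big),
\]
hence $G_0\le C\mu\vartheta\delta$. At the final time the noise has increased $e$ to $e(\tau)\ge\mu\delta/200$. Lemma~\ref{lem:doubling} and \eqref{eq:flat} now give
\[
\hat u(\tau,x)-\hat u(\tau,y)\le C\frac{|x-y|^2}{\mu\delta}+C\mu\vartheta\delta\qquad\text{for }|x|,|y|\le\sqrt\vartheta\,\delta .
\]
With $\mu=|x-y|/(2\sqrt\vartheta\,\delta)$, the right side is $C\sqrt\vartheta\,|x-y|$.

In the original variables, this says that $|Du(t)-p_0|\le C\eta^{1/8}$ almost everywhere on the ball of radius $\sqrt\vartheta\,\delta$ centred at $x_0+\xi_\tau Dw(x_0)$. Every point of $\R^N$ is such a centre, and $\eta$ is arbitrarily small. Hence $Du(t)$ is uniformly continuous. \qed

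\section{Optimality}\label{sec:opt}

Fractional Brownian paths are H\"older continuous of every order $h<H$. The next result therefore shows that, for $H\le1/2$, Theorem~\ref{thm:reg} is false for any larger exponent. The coefficients of the example depend on the path, as that theorem allows.

\begin{proposition}
Let $N\ge2$, let $\xi$ be H\"older continuous of order $h\le1/2$, and let $1-2h<\beta<1$. There are $T>0$, a bounded continuous matrix field $a(t,x)\ge0$ and a solution $u$ of \eqref{eq:main} with $F=\tr(aX)$, such that $u(t)\notin C^{1+\beta'}$ for all $\beta'>\beta$ and all $t\in[0,T]$.
\end{proposition}

\begin{proof}
We take $N=2$; further variables can be added as dummies. Assume $\xi_0=0$, and put $\kappa=\beta+2h-1>0$. Let $\phi$ be compactly supported, smooth away from $0$, and equal to $r^{1+\beta}\cos2\theta$ on the unit disc, in polar coordinates. There $|D\phi|$ is comparable to $r^\beta$, and
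\[
\det D^2\phi=-r^{2\beta-2}\big[\beta(1+\beta)(3-\beta)\cos^22\theta+4\beta^2\sin^22\theta\big]<0 .
\]
So $D^2\phi$ has eigenvalues of opposite signs, both of size $r^{\beta-1}$.

Let $\bar\xi(t,p)$ be the mollification of $\xi$ in time at the scale $|p|^{2/\beta}$. Let $\chi(p)=\chi_1(p/\rho)$, where $\chi_1$ is a smooth cutoff equal to $1$ on $B_1$ and supported in $B_2$, and $\rho$ is small. Let $T=\rho^{2/\beta}$. For $y\in\R^2$ and $p=D\phi(y)$, define
\[
\Theta(t,p)=\tfrac12|p|^2\big(\xi_t-\chi(p)\bar\xi(t,p)\big)\ \text{ if }|y|\le1,\qquad\Theta(t,p)=\tfrac12|p|^2\xi_t\ \text{ otherwise}.
\]
The two definitions agree near $|y|=1$. The usual estimates for mollifications give, for $t\le T$, $|y|\le1$ and $|p|\le2\rho$,
\[
|p|^{-2}|\Theta|+|p|^{-1}|D_p\Theta|+|D_p^2\Theta|\le C|y|^{2h},\qquad|\partial_t\bar\xi|\le C|y|^{2h-2}.
\]
Elsewhere $|D_p^2\Theta|\le C\rho^{2h/\beta}$. Thus $|D_p^2\Theta|\,|D^2\phi|\le C\rho^{\kappa/\beta}\le1/2$ for small $\rho$. It follows that $y\mapsto x=y+D_p\Theta(t,D\phi(y))$ is a bi-Lipschitz map of $\R^2$ fixing $0$. Define
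\[
u(t,x)=\phi(y)+p\cdot D_p\Theta-\Theta .
\]
Differentiation shows that $Du(t,x)=p$ and, for $x\neq0$,
\[
D^2u=D^2\phi\,(I+D_p^2\Theta\,D^2\phi)^{-1}.
\]
Hence $|Du(t,x)|$ is comparable to $|x|^\beta$ near $0$, and $u(t)\notin C^{1+\beta'}$. Moreover, for $0<|y|\le1$, $D^2u$ has eigenvalues $\lambda_+>0>\lambda_-$ of size $|x|^{\beta-1}$, with unit eigenvectors $e_\pm$.

For a smooth path one has $\partial_tu=-\partial_t\Theta$. Approximate the term $\xi_t$ in $\Theta$ by smooth paths, keeping $\bar\xi$ fixed. By stability, on $\{x\ne0\}$,
\[
du+\tfrac12|Du|^2\circ d\xi=\psi\,dt,\qquad\psi=\tfrac12|p|^2\chi(p)\,\partial_t\bar\xi\;1_{\{|y|\le1\}} .
\]
Here $|\psi|\le C|x|^{\kappa+\beta-1}$. Put
\[
a=\frac{\psi_+}{\lambda_+}\,e_+\otimes e_++\frac{\psi_-}{|\lambda_-|}\,e_-\otimes e_- ,
\]
with $a=0$ where $\psi=0$ and at $x=0$. Then $a\ge0$, $|a|\le C|x|^\kappa$, $a$ is continuous and compactly supported, and $\tr(aD^2u)=\psi$. So $u$ solves the equation away from $x=0$.

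At $x=0$ there is nothing to check. Indeed, $u(t,x)=\phi(y)+O(|y|^{1+\beta+\kappa})$ takes values of size $|x|^{1+\beta}$ with both signs, so no quadratic polynomial touches it there.
\end{proof}

\appendix
\section{Stochastic viscosity solutions}\label{app}

Let $\phi$ be a quadratic polynomial. For small $|s|$, the function $S_{-s}\phi$ is again quadratic and solves $\partial_s\Phi+\frac12|D\Phi|^2=0$. Hence
\[
\Phi(t,\cdot)=S_{-(\xi_t-\xi_{t_0})}\phi
\]
solves \eqref{eq:main} with $F=0$ for $t$ near $t_0$. We call $\Phi$ a \emph{test function}.

\begin{definition}\label{def:sol}
A bounded continuous function $u$ on $[0,T]\times\R^N$ is a \emph{subsolution} of \eqref{eq:main} if
\[
g'(t_0)\le F\big(t_0,x_0,D\phi(x_0),D^2\phi\big)
\]
whenever $\Phi$ is as above, $g\in C^1$, and $u-\Phi-g(t)$ has a local maximum at $(t_0,x_0)\in(0,T)\times\R^N$. It is a \emph{supersolution} if $-u$ is a subsolution for the path $-\xi$ and the operator $-F(t,x,-p,-X)$. It is a \emph{solution} if it is both.
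\end{definition}

This is the definition of Lions and Souganidis \cite{LS98,S19}, restricted to quadratic test functions. Our regularity and uniqueness statements therefore cover their solutions, as well as ordinary viscosity solutions when $\xi\in C^1$.

The notion is stable under locally uniform convergence of $(u,\xi,F)$. Indeed, a maximum becomes strict when we add $\eta|x-x_0|^2$ to $\phi$ and $(t-t_0)^2$ to $g$. Test functions depend continuously on $\xi$, so the usual argument applies.

Suppose that Assumption~\ref{as:isaacs} holds with $\gamma=1$ and that $u_0\in BUC(\R^N)$. Then $F$ satisfies \cite[Assumption~2.1]{GG}. By \cite{FGLS}, as stated in \cite[Theorem~A.1]{GG}, the viscosity solutions driven by smooth approximations of $\xi$ converge uniformly. The limit is a solution by stability, and it is bounded by $\|u_0\|_\infty+\Lambda T$.

\begin{lemma}\label{lem:conv}
Let $F$ be continuous and degenerate elliptic. Let $u$ be continuous, of at most linear growth, and satisfy the subsolution inequality of Definition~\ref{def:sol}. Let $\ell(t)=\mathrm{const}+\xi_t$ be positive on an open interval. There, $U(t)=S_{\ell(t)}u(t)$ is an ordinary viscosity subsolution of
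\[
\partial_tU\le F\big(t,x+\ell(t)DU,DU,D^2U\big).
\]
Likewise, if $v$ is a supersolution and $\ell(t)=\mathrm{const}-\xi_t>0$, then $V(t)=S_{-\ell(t)}v(t)$ satisfies $\partial_tV\ge F(t,x-\ell(t)DV,DV,D^2V)$.
\end{lemma}

\begin{proof}
Let $(a,p,X)$ be a parabolic superjet of $U$ at $(t_1,x_1)$, and let $y_1$ attain the supremum defining $U(t_1,x_1)$. Then $y_1=x_1+\ell(t_1)p$ and $X\ge-I/\ell(t_1)$. Given $\eta>0$, there are a quadratic polynomial $\psi$ and a function $g\in C^1$ such that
\[
D\psi(x_1)=p,\qquad D^2\psi=X_\eta:=X+\eta I,\qquad g'(t_1)=a,
\]
and $U\le\psi+g$ near $(t_1,x_1)$, with equality at that point. Thus
\[
u(t,y)\le\psi(x)+\frac{|x-y|^2}{2\ell(t)}+g(t)\qquad\text{for }(t,x)\text{ near }(t_1,x_1)\text{ and all }y .
\]
For $(t,y)$ near $(t_1,y_1)$, the right side is strictly convex in $x$, with minimizer near $x_1$. Hence $u\le S_{-\ell(t)}\psi+g$ near $(t_1,y_1)$, with equality at that point. The function $S_{-\ell(t)}\psi$ is a test function. At $(t_1,y_1)$ its gradient is $p$ and its Hessian is $X_\eta(I+\ell X_\eta)^{-1}\le X_\eta$. So $a\le F(t_1,y_1,p,X_\eta)$, and we let $\eta\to0$. The second claim follows by symmetry.
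\end{proof}

\end{document}
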